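\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\wO}{{\widehat{\mathcal O}}}
\newcommand{\tS}{{\widetilde S}}
\newcommand{\s}{\sigma}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sing}{\operatorname{Sing}}

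\begin{document}

\title[Normal crossings over the real and $p$-adic numbers]
{Resolution preserving normal crossings\\ over the real and $p$-adic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the complex numbers, singularities cannot always be reduced to normal
crossings without blowing up points that already have normal crossings in the
analytic sense. We show that the obstruction disappears over the real and
$p$-adic numbers, in every dimension. If a variety has normal crossings, or
more generally monomial singularities, at all rational points outside a
subvariety $F$, then smooth blowings-up over $F$ give it this property at all
rational points. We determine the large fields over which this is true. We
deduce that compact coherent real analytic sets in a compact manifold, and
hyperbolic hypersurfaces, can be resolved except for their monomial points,
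and that real and $p$-adic varieties with normal crossings have
compactifications with normal crossings at all rational points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Can the singularities of a variety be reduced to normal crossings by a
modification that leaves the normal crossings points untouched? (See
\cite{Ko} and \cite[Question 1.2]{BMmin}.) If normal crossings is meant in the
analytic sense, then the answer over $\IC$ is no: the two branches of the
pinch point $z^2=wy^2$ are exchanged by a loop in the $w$-axis. In this
article we settle the corresponding question for real and $p$-adic points.
The answer is yes in every dimension, subject to one evidently necessary
condition, and it remains yes for arbitrary unions of coordinate subspaces.

Throughout, $K$ is a field of characteristic zero. Divisors and inverse
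images of closed sets carry their reduced structure, and \emph{snc} means
simple normal crossings.

\begin{definitions}\label{def:mon}
Let $Z$ be a smooth $K$-variety, $X\subset Z$ a nowhere dense reduced closed
subscheme, and $E\subset Z$ a divisor. The pair $(X,E)$ is \emph{monomial} at
$a\in Z(K)$ if $E$ is snc at $a$ and $\wO_{Z,a}$ has a regular system of
parameters $(x_1,\dots,x_k,u_1,\dots,u_l)$ such that $E$ is defined by a
product of some of the $u_j$, and the ideal of $X$ is an irredundant
intersection
\begin{equation}\label{eq:mon}
P_1\cap\dots\cap P_m,\qquad P_i=(x_j:\ j\in\alpha(i)),
\end{equation}
where $\alpha(1)\cup\dots\cup\alpha(m)=\{1,\dots,k\}$. We allow $m=0$. The
$P_i$ are the \emph{branches} of $X$. We say that $X$ is \emph{monomial} at
$a$ if $(X,\emptyset)$ is; the term comes from \cite{BFR}. A monomial
hypersurface has \emph{normal crossings}.

Let $F\subset Z$ be closed and nowhere dense. An \emph{$F$-modification}
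$\s:Z'\to Z$ is a finite composite of blowings-up whose centres are regular
and lie over $F$. The \emph{strict transform} $X'$ is the closure of
$\s^{-1}(X\setminus F)$.
\end{definitions}

The coordinates in \eqref{eq:mon} are formal, but they are defined over $K$.
Over $\IR$, the irreducible curve $z^2=y^2+y^3$ has normal crossings at $0$,
while $z^2+y^2=0$ does not. This is the usual notion in real analysis.

A field $K$ is \emph{large} if every smooth connected $K$-variety with a
$K$-point has a Zariski-dense set of $K$-points \cite{Pop}. Given a prime $p$,
we call $K$ \emph{$p$-split} if $\xi^p-c$ is a product of linear factors in
$K[\xi]$, for every $c\in K$. Real closed fields, finite extensions of
$\IQ_\ell$, and $\IC(\!(t)\!)$ are large, and are not $p$-split for any $p$.

\begin{theorem}\label{thm:main}
Let $K$ be a large field and let $n\geq1$. The following are equivalent.
\begin{enumerate}
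\item $K$ is not $p$-split for any prime $p<n$.
\item Let $Z$ be a smooth $K$-variety of dimension at most $n$, and let
$X,F\subset Z$ be nowhere dense reduced closed subschemes. Suppose that $X$ is
monomial at every $K$-point of $Z\setminus F$. Then there is an
$F$-modification $\s:Z'\to Z$ such that
\begin{enumerate}
\item[(a)] $E'=\s^{-1}(F)$ is an snc divisor;
\item[(b)] $(X',E')$ is monomial at every $K$-point of $Z'$.
\end{enumerate}
\end{enumerate}
\end{theorem}

The hypothesis on $F$ in (2) is clearly necessary. Under (1), therefore, the
only monomial $K$-points that have to be modified are those in the Zariski
closure of the non-monomial $K$-points. If $X$ is a hypersurface, then (b)
says in particular that $\s^{-1}(X\cup F)$ has normal crossings at every
$K$-point.

\begin{corollary}\label{cor:comp}
Let $K$ be $\IR$ or a finite extension of $\IQ_\ell$. Let $X_0$ be a reduced
quasiprojective $K$-variety whose completed local ring at each $K$-point is
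that of a union of coordinate subspaces. Then $X_0$ is open and dense in a
projective variety $X'$ such that every $K$-point of $X'$ has the same
completed local ring as some $K$-point of $X_0$.
\end{corollary}

\begin{corollary}\label{cor:hyp}
Let $X\subset\IP^n_\IR$ be a reduced hypersurface which is hyperbolic; i.e.,
there is a real point $e\notin X$ such that every real line through $e$ meets
$X$ only in real points. Then the conclusion of Theorem \ref{thm:main}(2)
holds with a set $F$ containing no real normal crossings point of $X$.
\end{corollary}

The same proof applies in the real analytic category.

\begin{theorem}\label{thm:an}
Let $M$ be a connected real analytic manifold.
\begin{enumerate}
\item Let $f,g$ be nonzero analytic functions on $M$. Suppose that, at every
point where $g\neq0$, $f$ is a unit times a monomial in some analytic
coordinates. Then, over any relatively compact open subset of $M$, there is a
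finite composite $\s$ of blowings-up with smooth centres lying over $(g=0)$,
such that $f\circ\s$ is locally a unit times a monomial at every point.
\item Suppose that $M$ is compact, and let $X\subsetneq M$ be a coherent
analytic subset. Then there is a finite composite of blowings-up with smooth
centres lying over the non-monomial points of $X$, after which the strict
transform of $X$ and the exceptional divisor form a monomial pair at every
point.
\end{enumerate}
\end{theorem}

\begin{examples}
The real pinch point $z^2=wy^2$ fails to have normal crossings on the
half-line $z=y=0$, $w\leq0$. Any $F$ as in Theorem \ref{thm:main} therefore
contains the whole $w$-axis.

On the other hand, the irreducible hypersurface $z^2=(w^2+u^2)y^2$ has normal
crossings at every real point outside $F=(z=w=u=0)$. It has complex pinch
points along the lines $z=y=0$, $w=\pm iu$, which pass through the real point
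$0$. Blowing up $F$ gives $z^2=(1+u^2)y^2$ in the $w$-chart. The pinch points
persist, but they no longer approach the real locus.
\end{examples}

Resolution preserving \emph{simple} normal crossings is due to Szab\'o
\cite{Sz} and to Bierstone and Milman \cite{BMinv,BMmin}. Bierstone and Vera
Pacheco \cite{BV} extended it to varieties whose components are smooth and
transverse in arbitrary codimension. These theorems blow up the
self-intersections of an irreducible component. The known theorems that
preserve self-intersections have a weaker conclusion. Either further
singularities are admitted, as in \cite{BMmin}, \cite{BLM} and \cite{BBR} in
dimensions $2$, $3$ and $4$, and in \cite{BB} in general, or the result is a
stack obtained by weighted blowings-up \cite{BB,Wl,AT,BBB}. Theorem
\ref{thm:main} needs neither, because it concerns $K$-points only. We make no
claim about functoriality, and a centre of blowing up may contain monomial
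points of an intermediate transform, provided that they lie over $F$.

\subsection{Limits of monomial singularities}\label{subsec:limits}
To treat the algebraic and analytic cases together, we fix an excellent
$K$-algebra $A$, and \emph{scheme} will mean a separated scheme of finite type
over $A$. A \emph{$K$-point} is a closed point with residue field $K$. We say
that $A$ is \emph{large} if every connected regular scheme with a $K$-point
has a dense set of $K$-points. The cases we use are $A=K$ and the ring of
analytic functions on a compact real analytic manifold. Definitions
\ref{def:mon} apply to any regular scheme $Z$.

We say that $(X,E)$ is \emph{geometrically monomial} at an arbitrary point
$z\in Z$ if the conditions of Definitions \ref{def:mon} hold in the strict
henselization $\cO^{sh}_{Z,z}$. Such points form an open set $G$. The set
$G_m\subset G$ of points with exactly $m$ branches is regular, and the
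branches form a finite \'etale covering of $G_m$, the \emph{branch covering}
(Lemma \ref{lem:branches}).

A regular subscheme $S$ is \emph{transverse} to $E$ if $E$ is snc near $S$,
and at every point of $S$ the equations of the components of $E$ through that
point restrict to part of a regular system of parameters of $S$. Ordinary
resolution of singularities will reduce the problem to the following
situation.
\begin{enumerate}
\item[(i)] No component of $X$ lies in $E$, and $W$ is a union of components
of $E$.
\item[(ii)] $S\subset X$ is a connected regular closed subscheme, of
codimension $k$ in $Z$ and transverse to $E$.
\item[(iii)] $S^\circ:=S\setminus W$ is an open subset of $G_m$.
\end{enumerate}
Let $Y\to S^\circ$ be a Galois closure of the branch covering; i.e., a
connected component of the scheme of orderings of the $m$ branches.

\begin{theorem}\label{thm:unram}
Assume \emph{(i)--(iii)}. Suppose that $A$ is large, $\dim Z\leq n$, and $K$
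is not $p$-split for any prime $p<n$. Suppose also that $X$ is monomial at
every $K$-point of $S\setminus E$, and that every irreducible component of
$S\cap W$ has a $K$-point. Then $Y$ extends to an \'etale Galois covering
$\tS\to S$.
\end{theorem}

\begin{theorem}\label{thm:limit}
Assume \emph{(i)--(iii)}, and suppose that $Y$ extends to an \'etale Galois
covering $\tS\to S$. Then there is an $(S\cap W)$-modification $\s:Z'\to Z$
such that $(X',\s^{-1}(E))$ is geometrically monomial at every point of the
strict transform of $S$.
\end{theorem}

Over $\IR$, the fact underlying Theorem \ref{thm:unram} is Rellich's theorem
that real roots do not ramify \cite{Re}; see \cite{KP,KS} for several
variables. The proof of Theorem \ref{thm:limit} combines splitting at limit
points with ``cleaning'' blowings-up inside the exceptional divisor. This
method is due to Bierstone, Lairez and Milman \cite{BMmin,BLM}. For complex
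hypersurfaces, Theorem \ref{thm:limit} is close to the case of trivial
monodromy in the normal form theorem of Belotto da Silva and Bierstone
\cite{BB}. To handle arbitrary codimension, we describe cleaning in terms of
lattices in the conormal bundle of $S$.

Section \ref{sec:branches} contains the proofs of Theorem \ref{thm:unram} and
of (2)$\Rightarrow$(1) in Theorem \ref{thm:main}. Theorem \ref{thm:limit} is
proved in Section \ref{sec:limits}, and the remaining results in Section
\ref{sec:global}.

\section{Branches and cyclic singularities}\label{sec:branches}

\subsection{The branch covering}
Given submodules $B_1,\dots,B_m$ of a module, we write
$B_I=\bigcap_{i\in I}B_i$, where $I$ is a nonempty subset of $\{1,\dots,m\}$.

\begin{lemma}\label{lem:linear}
Let $B_1,\dots,B_m$ be submodules of a finite projective module over a
Noetherian ring. Suppose that, locally after a faithfully flat extension, they
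are spanned by subsets of one basis. Then there are projective submodules
$V_I$ such that
\[
\sum_i B_i=\bigoplus_I V_I,\qquad B_I=\bigoplus_{J\supset I}V_J .
\]
\end{lemma}

\begin{proof}
Sums and finite intersections commute with flat extension. Hence
$B_I/\sum_{J\supsetneq I}B_J$ is projective. Its rank $r_I$ is the number of
basis elements that belong to $B_i$ precisely for $i\in I$. Let $V_I$ be a
complement of $\sum_{J\supsetneq I}B_J$ in $B_I$. By descending induction,
$B_I=\sum_{J\supset I}V_J$. So $\bigoplus V_I\to\sum B_i$ is a surjection of
projective modules of the same rank $\sum r_I$, and is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $(\cO,\fm)\to(\cO',\fm')$ be a flat homomorphism of regular local rings
with $\fm\cO'=\fm'$. Let $P_1,\dots,P_m\subset\cO$ be ideals. If the $P_i\cO'$
are generated by subsets of one regular system of parameters, then so are the
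$P_i$.
\end{lemma}

\begin{proof}
Let $B_i$ be the image of $P_i$ in $\fm/\fm^2$. The image of
$\bigcap_{i\in I}P_i$ is $B_I$, since this is true over $\cO'$. Take $V_I$ as
in Lemma \ref{lem:linear}, and lift a basis of $V_I$ to $\bigcap_{i\in I}P_i$.
All these lifts together are part of a regular system of parameters. Those
with $i\in I$ generate a prime ideal contained in $P_i$, of the same height as
the prime $P_i$. So they generate $P_i$.
\end{proof}

\begin{lemma}\label{lem:branches}
\emph{(1)} The set $G$ is open, and the number of branches is upper
semicontinuous on $G$. Each $G_m$ is regular and transverse to $E$. Its
inverse image in the normalization of $X$ is a finite \'etale covering of
$G_m$ of degree $m$.

\emph{(2)} Let $\cO$ be the henselization or the strict henselization of a
local ring of $Z$. If the conditions of Definitions \ref{def:mon} hold in
$\wO$, then they hold in $\cO$.

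\emph{(3)} The pair $(X,E)$ is monomial at a $K$-point $a$ if and only if
$a\in G$ and the branch covering \emph{splits} at $a$; i.e., its fibre
consists of $K$-points.
\end{lemma}

\begin{proof}
(1) The parameters $(x,u)$ at $z\in G_m$ are defined on an \'etale
neighbourhood of $z$. By excellence, we can shrink it so that they define an
snc divisor and \eqref{eq:mon} holds throughout. There $G_m=(x=0)$, and the
normalization of $X$ is $\coprod V(P_i)$. All assertions follow.

(2) The completion of an excellent henselian local domain is a domain
\cite[18.9.2]{EGA}. So the branches in $\wO$ are extended from $\cO$, and Lemma
\ref{lem:descent} applies. The condition on $E$ says that the equations of its
components are independent modulo $\fm^2+\sum P_i$, and this descends too.

(3) ``Only if'' follows from (2). Conversely, if the covering splits, then the
Galois group of $K$ fixes each branch in
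$\cO^{sh}_{Z,a}=\cO^h_{Z,a}\otimes_K\overline K$. So the branches are extended
from $\cO^h_{Z,a}$, and we again apply Lemma \ref{lem:descent}.
\end{proof}

\subsection{Cyclic singularities}\label{subsec:cyclic}
We prove (2)$\Rightarrow$(1) in Theorem \ref{thm:main}, by applying Koll\'ar's
monodromy argument \cite{Ko} to the cyclic singularities of
\cite[Sect.\,2]{BLM}.

Suppose that $K$ is $p$-split, where $p<n$. Let $\epsilon\in K$ be a primitive
$p$th root of unity. Define $X\subset Z=\IA^{p+1}$ by the polynomial
\[
\prod_{i=0}^{p-1}\Bigl(\,\sum_{j=0}^{p-1}\epsilon^{ij}w^{j/p}x_j\Bigr)=0,
\]
and let $F=(w=0)$. At a $K$-point outside $F$, the function $w$ has a formal
$p$th root over $K$, and the $p$ factors are independent linear forms in $x$.
So $X$ has normal crossings there.

Let $Z'\to Z$ be any $F$-modification. By properness, the arc $x=0$, $w=t$
lifts to $\Spec K[\![t]\!]\to X'$, and its closed point gives a $K$-point
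$a'$. Suppose that $X'$ is monomial at $a'$. Over $\wO_{X',a'}$, the
normalization of $X'$ is then a disjoint union of closed subschemes. So its
fibre over the generic point of the arc consists of $K(\!(t)\!)$-points. But
the normalization of $X$ is given by $w=v^p$, $\sum v^jx_j=0$, and this fibre
is $\Spec K(\!(t^{1/p})\!)$, a contradiction.

\subsection{Absence of ramification}
In this subsection, $A$ is large. The first lemma is the standard twisting
argument (cf. \cite{De}).

\begin{lemma}\label{lem:twist}
Let $V$ be a connected regular scheme and $Y\to V$ a finite \'etale covering.
If $Y$ splits at every $K$-point of a nonempty open set $V_0$, then it splits
at every $K$-point of $V$.
\end{lemma}

\begin{proof}
Let $b\in V(K)$. The scheme $\mathrm{Isom}_V(Y,\,Y_b\times_KV)$ is finite and
\'etale over $V$, and has a $K$-point over $b$. The component through this
point has dense $K$-points. One of them lies over some $b'\in V_0(K)$, and
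then $Y_b\cong Y_{b'}$.
\end{proof}

\begin{lemma}\label{lem:rellich}
Let $S$ be a connected regular scheme, and $T\subset S$ a connected regular
divisor with a $K$-point. Let $Y$ be a connected \'etale Galois covering of a
nonempty open set $S^\circ\subset S\setminus T$, which splits at every
$K$-point of some nonempty open set. Let $e$ be the ramification index of $Y$
along $T$. Then $K$ is $p$-split for every prime $p$ dividing $e$.
\end{lemma}

\begin{proof}
Since $T(K)$ is dense in $T$, we can choose $b\in T(K)$ and shrink $S$ around
$b$ so that $T=(t=0)$ and $S^\circ=S\setminus T$. Write
$\wO_{S,b}=K[\![t,u]\!]$, where $u$ is a tuple of variables, and let $\Phi$ be
the field of fractions of this ring. Then $Y\times_S\Spec\Phi$ is a disjoint
union of copies of $\Spec L$, where $L/\Phi$ is Galois with ramification index
$e$ along $t=0$. In particular, $[L:\Phi]\geq e$.

Given $c\in K^*$, let $S_c\subset S\times\IA^1$ be defined by $t=cs^e$. This
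scheme is regular and connected, and $b_c=(b,0)$ is a $K$-point. By
Abhyankar's lemma and purity of the branch locus \cite[X, 3.6 and 3.1]{SGA},
the pull-back of $Y$ extends to a finite \'etale covering of $S_c$. By Lemma
\ref{lem:twist}, it splits at $b_c$. So it is trivial over
$\wO_{S_c,b_c}=K[\![s,u]\!]$. Thus $L$ embeds in the field of fractions of
$K[\![s,u]\!]$, which has degree $e$ over $\Phi$. Hence
\[
L\cong\Phi\bigl((t/c)^{1/e}\bigr),\quad\text{for every }c\in K^*.
\]
Being Galois, $L$ contains all $e$th roots of both $t$ and $t/c$, and therefore
all $e$th roots of $c$. But $K$ is algebraically closed in the field of
fractions of $K[\![s,u]\!]$. So $\xi^e-c$ splits over $K$. If $p$ divides $e$,
then every root of $\xi^p-c$ is a power of a root of $\xi^e-c$, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unram}]
We can assume that $S\cap W\neq\emptyset$, so that $k<n$. Let $\cN$ be the
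conormal bundle of $S$, and let $\Gamma\subset\mathfrak S_m$ be the group of
$Y$. On $Y$, the conormal spaces of the branches are distinct subbundles
$B_1,\dots,B_m$ of the pull-back of $\cN$. They span it, and $\Gamma$ permutes
them. The ranks $r_I$ of Lemma \ref{lem:linear} are constant on $Y$, and
$\sum r_I=k$. So $\Gamma$ acts on the set $\{I:r_I>0\}$, which has at most $k$
elements. If $\gamma\in\Gamma$ acts trivially, then $B_i=\bigoplus_{I\ni i}V_I$
equals $B_{\gamma(i)}$ for all $i$, so that $\gamma=1$. Hence $\Gamma$ embeds
in $\mathfrak S_k$, and every prime divisor of $|\Gamma|$ is less than $n$.

By Lemma \ref{lem:branches}(3), $Y$ splits at the $K$-points of
$S\setminus E$. By Lemma \ref{lem:rellich}, it is unramified along every
component of $S\cap W$. The normalization $\tS$ of $S$ in $Y$ is then \'etale
over $S$, by purity.
\end{proof}

\section{Limits of monomial singularities}\label{sec:limits}

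We will use resolution of singularities in the following two forms. Here $Z$
is any regular scheme.

\smallskip\noindent
(R) \emph{Let $E\subset Z$ be a divisor and $V\subset Z$ a reduced closed
subscheme. Let $\Delta$ be a nowhere dense closed set containing no component
of $V$, outside which $E$ is snc and $V$ is regular and snc with $E$. Then
there is a $\Delta$-modification after which the inverse image of $E$ together
with the exceptional divisor is snc, and the strict transform of $V$ is
regular and snc with this divisor.} This is \cite[Thms.\,1.1.3 and
1.1.9]{Te}.

\smallskip\noindent
(P) \emph{If $\cJ\subset\cO_Z$ is an ideal with nowhere dense zero set, then
there is a $V(\cJ)$-modification that makes $\cJ$ invertible.}
\smallskip

For schemes of finite type over an excellent local ring, (P) is
\cite[Main Thm.\,II]{Hi}. The general case follows by Noetherian induction.
Indeed, given a $V(\cJ)$-modification $Z'\to Z$, let $z$ be a point in the
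image of the closed set where $\cJ\cO_{Z'}$ is not invertible. Apply the local
case to $Z'\times_Z\Spec\cO_{Z,z}$. Extend each blowing-up in turn, by making
the closure of its centre regular using (R), and then blowing up this closure.
The image of the non-invertible locus strictly decreases.

In the rest of this section we assume the hypotheses of Theorem
\ref{thm:limit}. As above, $\cN$ is the conormal bundle of $S$, and
$B_1,\dots,B_m$ are the conormal bundles of the branches, on $Y$. Write
$\pi:\tS\to S$.

A \emph{lattice} is a coherent $\cO_S$-module of rational sections of $\cN$
which equals $\cN$ over $S^\circ$. A \emph{twist} of a lattice $\Lambda$ is a
lattice $\Lambda(D)$, where $D$ is an integral combination of components of
$S\cap W$. We call $\Lambda$ \emph{adapted} if, locally on $\tS$, the module
$\pi^*\Lambda$ has a basis such that each $B_i$ is spanned over $Y$ by a subset
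of it. Twists of adapted lattices are adapted, and so are their pull-backs by
$(S\cap W)$-modifications of $S$.

After a modification, we keep the notation $X,S$ for the strict transforms,
and $E,W,\tS$ for the inverse images. Theorem \ref{thm:limit} follows by
applying the next three lemmas in order.

\begin{lemma}\label{lem:lattice}
There is an $(S\cap W)$-modification $\tau:S'\to S$ such that $\tau^*\cN$ has
an adapted lattice.
\end{lemma}

\begin{lemma}\label{lem:clean}
There is an $(S\cap W)$-modification of $Z$ after which \emph{(i)--(iii)} still
hold and $\cN$ itself is adapted.
\end{lemma}

\begin{lemma}\label{lem:split}
Suppose that $\cN$ is adapted. After blowing up every component of $S\cap W$
sufficiently many times, $(X,E)$ is geometrically monomial along $S$.
\end{lemma}

\subsection{Linear normal forms}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
Let $\widetilde W=\pi^{-1}(S\cap W)$. Let $M_I\subset\pi^*\cN$ be the sheaf of
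sections whose restriction to $Y$ lies in $B_I$. For a positive integer $q$,
set
\begin{equation}\label{eq:lattice}
\widetilde\Lambda=\sum_I M_I\bigl(q\,|I|\,\widetilde W\bigr).
\end{equation}
The Galois group permutes the $M_I$ and preserves $|I|$. So
$\widetilde\Lambda=\pi^*\Lambda$, for a lattice $\Lambda$ on $S$.

Cover $\tS$ by finitely many affine open sets $U$ on which
$\widetilde W=(w=0)$. On the affine scheme $U\setminus\widetilde W$, Lemma
\ref{lem:linear} gives $\pi^*\cN=\bigoplus V_I$, with projections $p_I$. Choose
$q$ so that every $w^qp_I$ preserves $\pi^*\cN|_U$, for every $U$.

We claim that the $p_J$ preserve $\widetilde\Lambda|_U$. Let $v\in M_I(U)$.
Then $v=\sum_{J\supset I}p_Jv$, and $w^qp_Jv\in M_J(U)$. If $J\supsetneq I$,
it follows that
\[
w^{-q|I|}p_Jv\in w^{-q(|I|+1)}M_J(U)\subset w^{-q|J|}M_J(U)
\subset\widetilde\Lambda(U).
\]
Subtracting these terms from $w^{-q|I|}v$, we see that $w^{-q|I|}p_Iv$ also
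lies in $\widetilde\Lambda(U)$. This proves the claim. Thus
$\widetilde\Lambda|_U=\bigoplus_I p_I(\widetilde\Lambda|_U)$.

Apply (P) to the $k$th Fitting ideal of $\Lambda$, whose zero set lies in
$S\cap W$. The pull-back of $\Lambda$ modulo torsion is then locally free
\cite[I, 5.4.3]{RG}. Over each $U$ it inherits the direct sum decomposition
above. The summands are locally free, and their local bases together form an
adapted basis.
\end{proof}

\subsection{Cleaning}\label{subsec:clean}
We first compute the effect on $\cN$ of two kinds of blowing-up.

\smallskip\noindent
(A) \emph{Centres in $S$.} Let $\tau:S'\to S$ be an $(S\cap W)$-modification
such that $\tau^{-1}(S\cap E)$ is snc. Blow up $Z$ with the same centres. Then
the strict transform of $S$ is $S'$, its conormal bundle is a twist of
$\tau^*\cN$, and it is transverse to the inverse image of $E$.

Indeed, at each step, if $S=(x=0)$ and $t$ defines the exceptional divisor,
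then the strict transform of $S$ is $(x/t=0)$. This gives the first two
assertions. Transversality can be checked after completing at a point of the
original $S$. The completed ring is $R[\![x]\!]$, with $E$ defined by elements
of $R$, and $R[x]\to R[\![x]\!]$ is a regular homomorphism. So we can assume
that $Z$ is a vector bundle over its zero section $S$, and that $E$ is pulled
back from $S$. After each blowing-up, the strict transform of $S$ is again the
zero section of a vector bundle which is open in the blow-up, compatibly with
the projections. So, near $S'$, the inverse image of $E$ is pulled back from
the snc divisor $\tau^{-1}(S\cap E)$.

\smallskip\noindent
(B) \emph{Elementary transformations.} Let $T$ be a component of $S\cap W$, and
$Q\subset\cN|_T$ a subbundle. Let $\cN_Q\subset\cN$ be the lattice of sections
whose restriction to $T$ lies in $Q$. Then there are two blowings-up over $T$
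which induce the identity on $S$, preserve transversality to $E$, and replace
$\cN$ by $\cN_Q(2T)$.

First blow up $T$. The exceptional divisor is a projective bundle over $T$, on
which sections of $Q$ are linear forms. Their common zeros form a projective
subbundle $C$. Thus $C$ is globally defined, closed and regular. Now blow up
$C$. Take local parameters with $S=(x=0)$ and $T=(x=w=0)$, where $w$ defines a
component of $W$, and with $Q$ spanned by $x_1,\dots,x_r$. In the $w$-chart,
$x=wx'$ and $C=(w=x_1'=\dots=x_r'=0)$. After the second blowing-up, $S$ is
defined by
\[
x_1/w^2,\ \dots,\ x_r/w^2,\quad x_{r+1}/w,\ \dots,\ x_k/w,
\]
and $E$ has the same equations as before near $S$. The displayed functions
give a basis of $\cN_Q(2T)$.

\begin{proof}[Proof of Lemma \ref{lem:clean}]
Take $\tau:S'\to S$ and an adapted lattice $\Lambda$ from Lemma
\ref{lem:lattice}. After a twist, $\Lambda\subset\tau^*\cN$. Let $\fa_r$ be the
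ideal of $r\times r$ minors of this inclusion. Applying (P) and (R) on $S'$, we
can assume that all $\fa_r$ are invertible and that $\tau^{-1}(S\cap E)$ is
snc. By (A) and another twist of $\Lambda$, we can then assume that $S'=S$.

The inclusion $\Lambda\subset\cN$ is now locally diagonal (cf. \cite{HL}).
Indeed, over a local ring one entry $d_1$ generates $\fa_1$. After clearing its
row and column, the remaining block has ideals of minors $d_1^{-1}\fa_{r+1}$,
and we continue inductively. So $\cN$ has local bases $x_1,\dots,x_k$ with
\[
\Lambda=\langle d_1x_1,\dots,d_kx_k\rangle,\qquad d_1\mid d_2\mid\dots\mid d_k.
\]
Since $(d_r)=\fa_r\fa_{r-1}^{-1}$, the $d_r$ define global effective Cartier
divisors $D_1\leq\dots\leq D_k$, with multiplicities, supported on $S\cap W$.

If $D_k=0$, we are done. Otherwise, let $T$ be a component of $D_k$, and let
$r$ be the number of $D_i$ that do not contain $T$. The saturation $Q$ of the
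image of $\Lambda$ in $\cN|_T$ is locally spanned by $x_1,\dots,x_r$, so it is
a subbundle. Then $\Lambda\subset\cN_Q$ is locally diagonal, with divisors
\[
D_1\leq\dots\leq D_r\leq D_{r+1}-T\leq\dots\leq D_k-T.
\]
Apply (B), and replace $\Lambda$ by $\Lambda(2T)$. The sum of the
multiplicities of the $D_i$ decreases. After finitely many steps,
$\cN=\Lambda$.
\end{proof}

\subsection{Splitting}
The following proof has three steps. We first fix the normal cone of $X$ along
$S$, then show that each branch extends to the limit points, and finally
straighten all branches at once.

\begin{proof}[Proof of Lemma \ref{lem:split}]
Let $\cJ\subset\Sym\cN$ be the ideal of initial forms of $X$ along $S$, and let
$\cJ_0$ be its saturation with respect to $W$. Over $Y$, $\cJ$ is the
intersection of the ideals generated by the $B_i$. So, in an adapted basis $x$,
$\cJ_0$ is the monomial ideal
\[
J_0=\bigcap_{i=1}^m\,(x_j:\ j\in\alpha(i)).
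\]
Choose $q$ with $w^q\cJ_0\subset\cJ$ everywhere on $S$, where $w$ is a local
equation of $W$. Blow up each component of $S\cap W$ exactly $q$ times. Near
$S$, this is the substitution $x=w^qx'$.

Fix $z\in S$. Before the blowings-up, write the completion of $\cO^{sh}_{Z,z}$
as $R[\![x]\!]$. Here $x$ lifts an adapted basis, $R$ is a complete regular
local ring, and the components of $E$ are defined by part of a regular system
of parameters of $R$. For a monomial $x^\nu\in J_0$, the ideal of $X$ contains
a series $w^qx^\nu+(\text{terms of higher degree in }x)$. Substitute $x=w^qx'$
and divide by $w^{q(1+|\nu|)}$. The result lies in $R[\![x']\!]$, and in the
ideal of the strict transform, on which $w$ is not a zero divisor. We drop
primes, and let $\fa\subset R[\![x]\!]$ be the ideal of the strict transform.
We have shown:
\begin{equation}\label{eq:init}
\text{if }x^\nu\in J_0,\text{ then }\fa\text{ contains a series }
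x^\nu+(\text{higher degree in }x).
\end{equation}

Let $\Phi$ be an algebraic closure of the field of fractions of $R$. The local
ring of $Z$ at the generic point of $S$ maps to $\Phi[\![x]\!]$, and its
maximal ideal generates $(x)$. By (iii), $\fa\Phi[\![x]\!]=\bigcap P_i$, where
the $P_i$ are generated by subsets of one regular system of parameters. The
branch $P_i$ is tangent to $L_i=(x_j=0,\ j\in\alpha(i))$. So
\[
P_i=(x_j-h_{ij}:\ j\in\alpha(i)),
\]
where $h_{ij}$ is a series over $\Phi$, of order at least $2$, in the variables
$x_l$ with $l\notin\alpha(i)$. Write $h_{ij}^{(d)}$ for its homogeneous part of
degree $d$.

\smallskip
\emph{The $h_{ij}$ have coefficients in $R$.} Fix $i$. Let
$\mu=\prod_{l\notin\alpha(i)}x_l$, of degree $\delta$, say. If $i'\neq i$,
then $\alpha(i')\not\subset\alpha(i)$, so $\mu$ vanishes on $L_{i'}$. Hence
$x_j\mu\in J_0$ for $j\in\alpha(i)$. By \eqref{eq:init}, $x_j\mu+g_j\in\fa$,
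where $g_j\in R[\![x]\!]$ has order at least $\delta+2$ in $x$. Restricting to
the $i$th branch, we get
\[
\mu\,h_{ij}=-g_j\big|_{x_{j'}=h_{ij'},\ j'\in\alpha(i)}.
\]
A term on the right that involves some $h_{ij'}^{(e)}$ has degree at least
$\delta+1+e$. So the part of degree $\delta+d$ involves only those with $e<d$.
By induction on $d$, $\mu h_{ij}^{(d)}$ has coefficients in $R$. Since $\mu$ is
a monomial, so does $h_{ij}^{(d)}$.

\smallskip
\emph{The $h_{ij}$ can be removed by a coordinate change over $R$.} Suppose
that all $h_{ij}$ have order at least $d\geq2$. Let
$j\in\alpha(i)\cap\alpha(i')$. The intersection of the branches $P_i$ and
$P_{i'}$ is smooth and tangent to $L_i\cap L_{i'}$, and $h_{ij}=x_j=h_{i'j}$ on
it. So $h_{ij}^{(d)}$ and $h_{i'j}^{(d)}$ agree on $L_i\cap L_{i'}$. In other
words, a monomial that vanishes on neither $L_i$ nor $L_{i'}$ has the same
coefficient in both forms. Hence there is a form $h_j\in R[x]$ of degree $d$
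with
\[
h_j|_{L_i}=h_{ij}^{(d)},\quad\text{whenever }j\in\alpha(i).
\]
Replace every $x_j$ by $x_j-h_j$. Then \eqref{eq:init} still holds, so the new
$h_{ij}$ have coefficients in $R$, and they have order at least $d+1$. These
coordinate changes converge $(x)$-adically.

In the limit, $\fa\Phi[\![x]\!]=J_0\Phi[\![x]\!]$. Since $J_0$ is a monomial
ideal, $\fa\subset J_0R[\![x]\!]$. By \eqref{eq:init}, these two ideals have
the same initial forms, so they are equal by completeness. The equations of $E$
have not changed. Lemma \ref{lem:branches}(2) completes the proof.
\end{proof}

\section{Resolution at rational points}\label{sec:global}

The following theorem, with $A=K$, is the remaining implication of Theorem
\ref{thm:main}.

\begin{theorem}\label{thm:general}
Let $A$ be a large excellent $K$-algebra. Suppose that $K$ is not $p$-split for
any prime $p<n$. Then Theorem \ref{thm:main}(2) holds for every regular
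separated scheme $Z$ of finite type over $A$, of dimension at most $n$.
\end{theorem}

\begin{proof}
By (P), we can assume that $F$ is a divisor $E$. We replace $X$ by the closure
of $X\setminus E$. After each modification, $X$ denotes the strict transform
and $E$ the inverse image.

\medskip\noindent
(I) \emph{We can remove from $Z$, at any stage, a closed set without
$K$-points.} Let $U\subset Z$ be open with $U(K)=Z(K)$, and let
$C\subset U\cap E$ be regular and closed in $U$. By (R), the closure
$\overline C$ becomes regular after a $(\overline C\setminus U)$-modification.
Blowing it up then extends the blowing-up of $U$ along $C$ to an
$E$-modification of $Z$. The inverse image of $U$ again contains all
$K$-points.

\medskip\noindent
(II) \emph{We can assume that $Z\setminus E\subset G$.} The complement of $G$
in $Z\setminus E$ is closed in $Z\setminus E$ and has no $K$-points. We show by
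Noetherian induction that any nowhere dense closed set $H\subset Z\setminus E$
without $K$-points can be removed, after an $E$-modification. By induction, we
can remove $\Sing H$, so we can assume that $H$ is regular. By (R), we can then
assume that its closure $\overline H$ in $Z$ is regular. Since $A$ is large and
$H$ is open and dense in $\overline H$, the latter has no $K$-points. We remove
it, by (I).

\medskip\noindent
(III) Let $\Sigma_m$ be the closure of the set of points of $Z\setminus E$
where $X$ has at least $m$ branches. By Lemma \ref{lem:branches}(1),
$\Sigma_m\cap G=\bigcup_{m'\geq m}G_{m'}$. We arrange that $\Sigma_m\subset G$,
by descending induction on $m\geq1$. For large $m$, $\Sigma_m$ is empty.

Suppose that $\Sigma_{m+1}\subset G$, and let $\Delta=Z\setminus G\subset E$.
By (P), we can make the inverse image of $\Delta$ a divisor $W\subset E$. Then
$Z\setminus W\subset G$ and $W\cap\Sigma_{m+1}=\emptyset$. All further centres
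in this step lie over $W$. We can therefore work in $Z\setminus\Sigma_{m+1}$:
the centres will be closed in the whole scheme, and a neighbourhood of
$\Sigma_{m+1}$ will be unchanged.

Outside $W$, the set $\Sigma_m\setminus\Sigma_{m+1}$ equals $G_m$, so it is
regular and transverse to $E$. By (R), we can assume that it is regular and
transverse to $E$ everywhere. Let $S$ be one of its connected components. By
(I), we can remove the irreducible components of $S\cap W$ that have no
$K$-points. Conditions (i)--(iii) of \S\ref{subsec:limits} hold, and Theorem
\ref{thm:unram} applies. By Theorem \ref{thm:limit}, we get $S\subset G$ after
an $(S\cap W)$-modification. This does not affect the other components, which
we treat in turn. Then $\Sigma_m\subset G$.

\medskip\noindent
(IV) We now have $X=\Sigma_1\subset G$. Let $a\in X(K)$, say $a\in G_m$. The
branch covering splits at the $K$-points of the dense open subset
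$G_m\setminus E$ of $G_m$. By Lemma \ref{lem:twist}, it splits at $a$. So
$(X,E)$ is monomial at $a$, by Lemma \ref{lem:branches}(3).

Finally, extend the whole sequence to the original scheme, as in (I). Apply (R)
to make $E$ snc, with centres over its non-snc locus. This locus contains no
$K$-point of $X$, and an snc divisor forms a monomial pair with $X$ at every
$K$-point outside $X$. So (a) and (b) hold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
Embed $X_0$ as a nowhere dense locally closed subscheme of a projective space
$Z$. Let $X$ be its closure, and $F=X\setminus X_0$. Any presentation of a
complete local $K$-algebra is obtained from a minimal one by adjoining
variables to the ideal and changing coordinates. So $X$ is monomial at the
$K$-points outside $F$, and Theorem \ref{thm:main} gives $X'$. Let
$a\in X'(K)$, say $a\in G_m$. The component of $G_m$ through $a$ is not
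contained in $E'$, so it contains a $K$-point $b$ of $X_0$. The ranks $r_I$ of
Lemma \ref{lem:linear} are the same at $a$ and $b$, up to renumbering the
branches. They determine \eqref{eq:mon}, and hence the completed local ring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Let $F$ be the closed set where $X$ is not geometrically monomial. By Lemma
\ref{lem:branches}(3), it is enough to show that the complex analytic branches
of $X$ at any real point are real. Take affine coordinates $(y,z)$ at that
point in which the lines through $e$ are $y=\text{const}$. Each branch is
defined by a Weierstrass polynomial in $z$. For small real $y$, its roots give
points of $X$ on a real line through $e$, so they are real. Its coefficients
are therefore real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:an}]
First suppose that $M$ is compact. The ring $A=\cO(M)$ of analytic functions is
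regular and excellent, its maximal ideals are the points of $M$, and its
completed local rings are those of $M$ \cite[Ch.\,VIII]{ABR}. If $V$ is a
regular scheme of finite type over $A$, then $V(\IR)$ is a real analytic
manifold with the same completed local rings as $V$. A nonzero element of
$\cO_{V,a}$, $a\in V(\IR)$, is thus nonzero at real points arbitrarily near $a$.
So $A$ is large, and Theorem \ref{thm:general} applies to $Z=\Spec A$. On real
points, a blowing-up with regular centre is an analytic blowing-up with smooth
(possibly empty) centre. By Lemma \ref{lem:branches}(2), the coordinates at a
monomial point can be taken in the henselization, and are then analytic.

\smallskip
(1) In the compact case, take $X=V(f)_{\mathrm{red}}$ and
$F=V(g)_{\mathrm{red}}$. Reduction commutes with completion, by excellence, so
$X$ is monomial at the real points outside $F$. After the modification,
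$f\circ\s$ vanishes only on $X'\cup E'$, so it is locally a unit times a
monomial.

In general, let $\Omega\subset M$ be open and relatively compact, and let
$\varphi:M\to[0,\infty)$ be a proper analytic function. The sets of points of
$(g\neq0)$ where $(f=0)$ has a given number of branches are submanifolds. By
Sard's theorem, choose $c>\sup_\Omega\varphi$ which is a regular value of
$\varphi$ and of its restrictions to all of them. Then
\[
\widehat M=\{(y,t)\in M\times\IR:\ t^2=c-\varphi(y)\}
\]
is a compact manifold, and the pull-backs of $f,g$ satisfy the hypothesis of
(1) on each of its components. Indeed, $\widehat M\to M$ is a local isomorphism
where $t\neq0$. Where $t=0$ and $g\neq0$, the function $c-\varphi$ can be taken
as a coordinate on $M$ not occurring in the monomial, and it is replaced by $t$
on $\widehat M$. Apply the compact case, and restrict to the copy of $\Omega$
in $(t>0)$.

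\smallskip
(2) Let $\fa\subset A$ be the ideal of all functions vanishing on $X$. Let $F$
be the closed subset of $Z$ where $V(\fa)$ is not geometrically monomial. By
coherence and Cartan's Theorem A, $\fa\cO_{M,a}$ is the ideal of the germ
$X_a$. It is therefore a real ideal, and so are its minimal primes
\cite[Lemma 4.1.5]{BCR}. (An ideal is \emph{real} if it contains a sum
$\sum h_j^2$ only when it contains every $h_j$.)

Let $a\in X\setminus F$, and let $P\subset\cO_{M,a}\otimes\IC$ be a branch. If
$h\in P$, then
$(\operatorname{Re}h)^2+(\operatorname{Im}h)^2=h\bar h$ lies in the minimal
prime $P\cap\cO_{M,a}$. So $\operatorname{Re}h$ and $\operatorname{Im}h$ lie in
$P$, and $P$ is invariant under conjugation. By Lemma \ref{lem:branches}(3),
$F(\IR)$ is exactly the set of non-monomial points of $X$. Theorem
\ref{thm:general} now gives the result.
\end{proof}

\begin{remark}\emph{Quadratic cones.}
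Theorem \ref{thm:main} does not extend to the simplest non-monomial
singularity. Define $X\subset\IA^5_\IR$ by
\[
z^2+w\bigl(x^2-(1+u^2)y^2\bigr)=0.
\]
At every real point with $w\neq0$, $X$ is either smooth or analytically the
product of the cone $x^2+y^2=z^2$ with a plane. Suppose that $X'\to X$ is
proper, is an isomorphism over $(w\neq0)$, and that $X'$ has only these two
types of real points. The valuation $\operatorname{ord}_w$ of $\IR(u,w)$ has a
centre on the strict transform $S'$ of the plane $(x=y=z=0)$. This centre is
birational to the $u$-axis, so it has real points. Near them, the projectivized
normal cone of $X'$ along $S'$ is a smooth conic bundle. Hence the generic
conic has good reduction at $\operatorname{ord}_w$. But its quaternion algebra
$(-w,\,1+u^2)$ has residue $1+u^2$, which is not a square in $\IR(u)$. So no
such $X'$ exists.
\end{remark}

\end{document}
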